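\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ww}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ret}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\begin{frontmatter}
\title{Coincidence for reducible Pisot substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider a primitive substitution whose Perron eigenvalue $\lambda$ is an irrational Pisot number. We prove that if its tiling flow does not have pure discrete spectrum, then its matrix has at least two eigenvalues besides the conjugates of $\lambda$. If $\lambda$ is a unit, two of these eigenvalues are nonzero. If $\lambda$ is a quadratic unit, the square of its minimal polynomial divides the characteristic polynomial modulo every prime factor of the coincidence rank. It follows that the spectrum is always pure discrete on three letters, which is optimal. It also follows that a fixed point of a primitive substitution, on any alphabet, generates a subshift with pure discrete spectrum as soon as it has bounded Abelian complexity and its growth rate is a unit.
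\end{abstract}
\end{frontmatter}

\section{Introduction}
Two infinite words are \emph{Abelian comparable} if they have arbitrarily long prefixes with the same Parikh vector. Bucci, De Luca and Zamboni~\cite{BDZ} showed that, with one exception, this holds for any two Sturmian words of the same slope, and they described the resulting factorizations. Their motivation was the \emph{strong coincidence conjecture}. It predicts that for an irreducible Pisot substitution $\sigma$ and any letters $a,b$, one can write
\begin{equation}\label{eq:sc}
\sigma^j(a)=vxs,\qquad \sigma^j(b)=v'xs'
\end{equation}
for some $j$, some letter $x$ and some Abelian equivalent words $v,v'$. The stronger \emph{Pisot substitution conjecture} predicts that the associated dynamical system has pure discrete spectrum; see~\cite{ABBLS} for a survey.

On two letters, these statements are due to Barge and Diamond~\cite{BD} and to Hollander and Solomyak~\cite{HS}. Proofs in the general irreducible case have recently been announced: see~\cite{Nak} and the three texts listed in~\cite[Remark~1.1]{BMNST}. We have not checked them and do not use them. Our arguments cover the irreducible case too, but we claim no priority for it.

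Our subject is the \emph{reducible} case, in which pure discreteness can really fail~\cite{BG,BBJS}. It has been established for particular families, such as $\beta$-substitutions~\cite{Bbeta}, and it can be tested on a given substitution~\cite{AL}. We ask how much the additional eigenvalues must contribute before it can fail.

\medskip
Let $\sigma$ be a primitive substitution on an alphabet $A$, with incidence matrix $M$ and Perron eigenvalue $\lambda$. Unless otherwise stated, \emph{$\lambda$ is a Pisot number of degree $d\geq2$}, and $f$ is its minimal polynomial. We assume that $\sigma(a_0)$ begins with $a_0$ for some letter $a_0$, and put $\Ww=\sigma^\omega(a_0)$. This can be arranged by passing to a power of $\sigma$. The only statements below that are affected by this change are Theorem~\ref{thm:main}(3) and Corollary~\ref{cor:quad}.

A positive left eigenvector of $M$ gives lengths $\ell(a)\in\Qq(\lambda)$, which we extend additively to words and to $\Zz^A$. Laying intervals of these lengths end to end turns $\Ww$ into a tiling of $[0,\infty)$. The \emph{tiling flow} is the suspension, with roof function $\ell$, of the two-sided subshift $X_\sigma$ generated by $\Ww$. Its phase space is denoted by $\Omega$.

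We call a nonempty word $r$ with first letter $a$ a \emph{return word} if $ra$ is a factor of $\Ww$. The Parikh vectors of return words generate a subgroup $\Ret\subseteq\Zz^A$, and $M\Ret\subseteq\Ret$. Put $\Lambda=\ell(\Ret)$. This is a free abelian group of rank $d$, dense in $\Rr$, with $\lambda\Lambda\subseteq\Lambda$. Hence the characteristic polynomial of $M$ on $\Ret$ can be written as
\begin{equation}\label{eq:chi}
\chi=f\,g,\qquad g\in\Zz[x].
\end{equation}
It divides the characteristic polynomial of $M$.

A \emph{tile} is a translate, by an element of $\Lambda$, of one of the labelled intervals of the tiling given by $\Ww$. Tiles are regarded as open intervals. If $e$ is a tile, $\sigma(e)$ is the sequence of tiles obtained by multiplying $e$ by $\lambda$ and subdividing it according to $\sigma$. Two tiles $e,e'$ are \emph{separated} if $\sigma^j(e)$ and $\sigma^j(e')$ have no tile in common, for all $j\geq0$.

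Let $c$ be the largest cardinality of a family of pairwise separated tiles having a common point. A family of this cardinality is a \emph{stack}. The number $c$ is the \emph{coincidence rank} of Barge and Kwapisz~\cite{BK}; see also~\cite{Bfac}. Its relation with the spectrum comes from the overlap criterion.

\begin{thm}[See~\cite{Sol} and {\cite[Theorem~4.7]{LMS}}]\label{thm:overlap}
The tiling flow has pure discrete spectrum if and only if the following holds. Whenever $e,e'$ belong to the tiling given by $\Ww$, $r$ is a return word, and $e$ meets $e'-\ell(r)$, these two tiles are not separated. In particular, the spectrum is pure discrete if $c=1$.
\end{thm}

The closest earlier result on the failure of pure discreteness is the following.

\begin{thm}[See Barge~\cite{Bfac}]\label{thm:barge}
If $c=2$ and the norm of $\lambda$ is odd, then $\dim H^1(\Omega;\Qq)\geq 2d-1$.
\end{thm}

Barge's proof uses a double cover, and he raises the problem of treating higher coincidence ranks.

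\medskip
Our main result (Theorem~\ref{thm:main}) applies to every $c>1$. It states that $g$ has degree at least $2$, that $g$ has two nonzero roots modulo each prime dividing $c$ but not the norm of $\lambda$, and that $f$ divides $g$ modulo such a prime when $d=2$. We derive the following consequences.
\begin{enumerate}
\item The tiling flow has pure discrete spectrum whenever $|A|\leq d+1$. This settles the case of three letters, and four letters allow counterexamples.
\item When $\lambda$ is a unit, irreducibility can be replaced by bounded Abelian complexity, with no restriction on the alphabet.
\item For quadratic units, one polynomial division gives a sufficient condition for pure discreteness, again on any alphabet.
\item The bound in Theorem~\ref{thm:barge} extends to all coincidence ranks for units of degree $d\leq3$.
\end{enumerate}
The bound in the first item is optimal for $d=2$. For $d\geq3$ we do not determine the optimal bound.

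In Section~2 we record which tiles eventually agree near a generic point, and turn this information into a module over $\Zz[\Lambda]$. The underlying equivalence of tiles is the one studied in~\cite{BD,BK,Bfac}. In Section~3 we count the generators of this module.

\section{Comparison of tiles: colour functions}

\subsection{The graph of tiles}
Attach two symbols $a^-,a^+$ to each letter $a$, and identify $a^+$ with $b^-$ whenever $ab$ is a factor of $\Ww$. Let $\Gamma$ be the connected graph whose vertices are the resulting classes, with an edge $a$ from $a^-$ to $a^+$ for each letter. Let $o$ be the class of $a_0^-$. The next lemma is a form of the known description of letter coboundaries; compare~\cite{BCE}.

\begin{lemma}\label{lem:graph}
We have $\Ret=H_1(\Gamma;\Zz)$. The tiles are the edges of a connected covering graph $\widetilde\Gamma$ of $\Gamma$ with deck group $\Lambda$. Its vertices are pairs $(v,x)$, where $v$ is a vertex of $\Gamma$ and $x\in\Rr$ is a position. The vertices over $o$ are the $(o,x)$ with $x\in\Lambda$.
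\end{lemma}
\begin{proof}
Return words are closed paths, so $\Ret\subseteq H_1(\Gamma;\Zz)$. Let $P(a^-)\in\Zz^A/\Ret$ be the class of any prefix of $\Ww$ that is followed by $a$, and let $P(a^+)$ be the class of that prefix extended by $a$. These classes do not depend on the prefix, and $P(a^+)=P(b^-)$ if $ab$ is a factor. So $P$ is a function on vertices whose increment along $a$ is the class of $a$. Thus every cycle lies in $\Ret$.

Take as vertices of $\widetilde\Gamma$ the pairs $(v,x)$ with $x$ in the coset $\ell(P(v))$ of $\Lambda$. The covering is connected because the lengths of the cycles of $\Gamma$ generate $\Lambda$.
\end{proof}

Since $\sigma$ maps factors to factors, it induces a map on the vertices of $\Gamma$, which fixes $o$. It therefore acts on $\widetilde\Gamma$, sending $(v,x)$ to $(\sigma v,\lambda x)$ and edges to paths.

Let $t\in e$, and suppose that $\lambda^jt$ is not an endpoint of a tile. The \emph{$j$-th descendant of $e$ at $t$} is the tile of $\sigma^j(e)$ containing $\lambda^jt$.

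\begin{lemma}
The number $c$ is finite.
\end{lemma}
\begin{proof}
For $x\in\Qq(\lambda)$, let $x^*$ be the vector of its $d-1$ other Galois conjugates. If $e$ starts at $x$, each tile of $\sigma^j(e)$ starts at a point $y=\lambda^jx+\sum_{i<j}\lambda^is_i$, with the $s_i$ in a fixed finite set. As $\lambda$ is Pisot, $\|y^*\|\leq K$ for all large $j$, where $K$ does not depend on $e$.

All starting points lie in a finitely generated subgroup of $\Qq(\lambda)$, which the map $y\mapsto(y,y^*)$ embeds discretely. So the number of tiles with $\|y^*\|\leq K$ containing a given point is uniformly bounded. Finally, the descendants of pairwise separated tiles at a suitable common point are distinct.
\end{proof}

\subsection{Colours}
For tiles $e,e'$, let $U(e,e')$ be the union of the intervals $\lambda^{-j}e''$, where $j\geq0$ and $e''$ is a tile of both $\sigma^j(e)$ and $\sigma^j(e')$. This set is open, so its boundary is nowhere dense. Remove from $\Rr$ all these boundaries and all endpoints of tiles, together with their images under the group generated by $\Lambda$ and $t\mapsto\lambda t$. By Baire's theorem the remaining set $G$ is dense. It is invariant under that group.

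Two tiles containing $t\in G$ have the \emph{same colour at $t$} if their $j$-th descendants at $t$ are equal for some $j$, that is, if $t\in U(e,e')$. This is an equivalence relation. For a given pair of tiles, its validity is locally constant in $t\in G\cap e\cap e'$. Let $K_t$ be the set of colours at $t$.

\begin{lemma}\label{lem:colours}
For every $t\in G$ there are exactly $c$ colours at $t$.
\end{lemma}
\begin{proof}
As $\Lambda$ is dense, some translate of a stack has $t$ as a common point. This gives $c$ colours. Conversely, suppose that $e_1,\dots,e_m$ have different colours at $t$. Some open interval $J$ around $t$ misses all the sets $U(e_i,e_k)$ with $i\neq k$. For large $j$, the $j$-th descendants at $t$ lie inside $\lambda^jJ$, and hence are pairwise separated. So $m\leq c$.
\end{proof}

Translation by $u\in\Lambda$ gives a bijection $K_t\to K_{t+u}$. Taking first descendants gives an injection $K_t\to K_{\lambda t}$, which is a bijection by Lemma~\ref{lem:colours}.

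Let $k$ be one of $\Zz$, $\Qq$, $\Fp$. A \emph{colour function} $\varphi$ over $k$ assigns an element of $k$ to each pair formed by a point $t\in G$ and a colour at $t$. We write $\varphi(e,t)$ for its value on the colour of $e$ at $t$, and we require $t\mapsto\varphi(e,t)$ to be locally constant on $G\cap e$ for every tile $e$. The constant function with value $1$ is denoted by $\one$. The \emph{trace} $\tr\varphi(t)$ is the sum of the $c$ values of $\varphi$ at $t$.

The bijections above make the colour functions a module $F_k$ over the Laurent polynomial ring $k[\Lambda]$. We write $X^u$ for the monomial acting as translation by $u$. They also define a $k$-linear bijection $\sigma$ of $F_k$ onto its image, satisfying
\[
\sigma(h\varphi)=h^\sigma\,\sigma\varphi,\qquad\text{where }(X^u)^\sigma=X^{\lambda u}.
\]
To a tile $e$ we attach the colour function $[e]$, equal to $1$ on the colour of $e$ at each $t\in G\cap e$, and to $0$ elsewhere. We extend this notation additively to finite integer chains of tiles. Then $\sigma[z]=[\sigma z]$.

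\begin{lemma}\label{lem:div}
Let $k$ be a field and $0\neq h\in k[\Lambda]$. Multiplication by $h$ is bijective on the colour functions that vanish for $t\ll0$. It is also bijective on those that vanish for $t\gg0$.
\end{lemma}
\begin{proof}
Write $h=\gamma X^u(1-h_1)$, where $\gamma\in k$ is nonzero and all exponents of $h_1$ are positive real numbers. On functions vanishing for $t\ll0$, the series $\gamma^{-1}X^{-u}\sum_ih_1^i$ acts as a locally finite sum and inverts $h$. The other case is symmetric.
\end{proof}

The key property of colour functions is that a $\sigma$-stable family of them cannot satisfy a linear recurrence, except trivially. To prove this we use the following result.

\begin{thm}[See~\cite{BiG} and {\cite[Chapter~3]{MS}}]\label{thm:bg}
Let $V$ be a nonempty closed subvariety of dimension $m$ of the torus $\Hom(\Lambda,\bar k^\times)$. Its tropical variety $\Trop V\subseteq\Hom(\Lambda,\Rr)$, taken for the trivial valuation, is a finite union of rational polyhedral cones and has dimension $m$. The operation $\Trop$ preserves inclusions and commutes with monomial maps.
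\end{thm}

\begin{prop}\label{prop:torsion}
Let $k$ be a field, and let $\Theta\subseteq F_k$ be a finitely generated torsion $k[\Lambda]$-module with $\sigma\Theta\subseteq\Theta$. Then $\Theta\subseteq k\one$.
\end{prop}
\begin{proof}
We may assume $\Theta\neq0$. We first show that $\Theta$ has finite dimension. Let $\mathfrak a\neq0$ be its annihilator, $V$ the zero set of $\mathfrak a$, and $m=\dim V<d$. If $h^\sigma\in\mathfrak a$, then $\sigma(h\Theta)=0$, and so $h\in\mathfrak a$. Thus $V\subseteq\Phi(V)$, where $\Phi$ is the finite monomial map dual to $h\mapsto h^\sigma$.

By Theorem~\ref{thm:bg}, the $m$-dimensional cones of $\Trop V$ span finitely many rational subspaces, and this finite set is contained in its image under the transpose of $\lambda$. So some power $\lambda^j$ preserves one of these subspaces. Since $\lambda$ is Pisot, $\lambda^j$ has degree $d$, and it preserves no proper nonzero rational subspace. Hence $m=0$, and $\Theta$ has finite dimension. As $\sigma$ is injective, it follows that $\sigma\Theta=\Theta$.

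Choose a factor $w$ of $\Ww$ that contains every letter and is so long that the distances between equal letters in it generate $\Lambda$. Fix a tile $e$. As $\Theta$ has finite dimension, there is an open interval $J\subseteq e$ on which $\theta(e,\cdot)$ is constant for every $\theta\in\Theta$. For large $j$, the part of $\sigma^j(e)$ inside $\lambda^jJ$ contains a sequence $W$ of consecutive tiles spelling $w$. Since $\sigma^j\Theta=\Theta$, each $\theta\in\Theta$ takes a single value $\nu(\theta)$ along all the tiles of $W$.

If $e'$ and $e'+u$ both belong to $W$, then $\nu(X^u\theta)=\nu(\theta)$ for all $\theta\in\Theta$. These vectors $u$ generate $\Lambda$, so the equality holds for every $u\in\Lambda$. Every tile has the form $e'-u$ with $e'\in W$ and $u\in\Lambda$, and
\[
\theta(e'-u,t)=(X^u\theta)(e',t+u)=\nu(\theta).
\]
Therefore $\theta=\nu(\theta)\one$.
\end{proof}

Let $E$ be a finitely generated $k[\Lambda]$-module of colour functions with bounded support, such that $\sigma E\subseteq E$. It is torsion-free by Lemma~\ref{lem:div}. Its reflexive hull $E^{**}$ consists of the fractions $y=\varphi/h$, with $\varphi\in E$ and $h\neq0$, for which the ideal $\{h':h'y\in E\}$ lies in no prime of height one. It is finitely generated.

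We extend $\sigma$ to fractions by $\sigma(\varphi/h)=\sigma\varphi/h^\sigma$. The ring $k[\Lambda]$ is finite and free over its image under $h\mapsto h^\sigma$, so primes of height one contract to primes of height one. Hence $\sigma E^{**}\subseteq E^{**}$.

When $k$ is a field, Lemma~\ref{lem:div} realizes a fraction $y$ as a colour function in two ways: as $y^+$, vanishing for $t\ll0$, and as $y^-$, vanishing for $t\gg0$. We call $\tau(y)=y^+-y^-$ the \emph{tail} of $y$.

\begin{cor}\label{cor:tail}
If $k$ is a field and $y\in E^{**}$, then $\tau(y)\in k\one$.
\end{cor}
\begin{proof}
The map $\tau$ is $k[\Lambda]$-linear, commutes with $\sigma$, and vanishes on $E$. So Proposition~\ref{prop:torsion} applies to $\Theta=\tau(E^{**})$.
\end{proof}

\subsection{The module of a substitution}
From now on $R=\Zz[\Lambda]$, and $I$ is the ideal generated by the elements $1-X^u$. It is the kernel of the map $h\mapsto h(1)$ that sums the coefficients. The boundary $\partial e$ of a tile is its initial vertex minus its final vertex.

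Let $C$ be the $R$-module of finite integer chains $z$ in $\widetilde\Gamma$ whose boundary is supported over $o$. For $z\in C$ write $\partial z=\delta(z)\cdot(o,0)$, with $\delta(z)\in R$. A spanning tree of $\Gamma$ gives a basis of loops at $o$, and their lifts form a basis of $C$. Consequently $C$ is free of rank $\deg\chi$, and
\begin{equation}\label{eq:C}
C/IC\cong\Ret,\qquad\delta(C)=I,\qquad\sigma C\subseteq C,\qquad\delta(\sigma z)=\delta(z)^\sigma.
\end{equation}
Under the first isomorphism, $\sigma$ acts as $M$. We put
\[
E=\{[z]:z\in C\}\subseteq F_\Zz,\qquad B=E^{**}.
\]
If $H$ is the indicator function of $(0,\infty)$, then $\tr[z]=\delta(z)H$. So $\delta$ is well defined on $E$. It extends to an $R$-linear map $\delta:B\to R$, because $R$ is reflexive. For $y\in B$ we compute $y^+$ and $\tau(y)$ over $\Qq$, and we have $\tr y^+=\delta(y)H$.

\begin{prop}\label{prop:eps}
There are $\eps\in F_\Zz$ and $j\geq0$ such that
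\begin{enumerate}
\item $\eps$ vanishes for $t\ll0$, equals $\one$ for $t\gg0$, and $\tr\eps=cH$;
\item $(1-X^u)\eps\in E$ for all $u\in\lambda^j\Lambda$;
\item $\sigma\eps-\eps\in E$.
\end{enumerate}
In particular $\eps\in B$, $\delta(\eps)=c$ and $\tau(\eps)=\one$.
\end{prop}
\begin{proof}
Let $P=\{e_1,\dots,e_c\}$ be a stack. On the intersection of its tiles we have $\sum[e_i]=\one$. Let $\eps_P$ be equal to $\sum[e_i]$ up to this intersection, and to $\one$ from there on. A \emph{step with stack $P$} is a function $\eps_P+[\gamma]$, where $\gamma$ is a chain such that the sum of $\partial\gamma$ and the initial vertices of the $e_i$ is supported over $o$. We make three observations.
\begin{itemize}
\item Two steps with the same stack differ by an element of $E$.
\item A translate of a step by an element of $\Lambda$ is a step.
\item If $t\in G$ is a common point of $P$, the image under $\sigma^j$ of a step with stack $P$ is a step whose stack consists of the $j$-th descendants at $t$. To see this, add to $\sigma^j\gamma$ the tiles of each $\sigma^j(e_i)$ that precede the descendant.
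\end{itemize}

Let $\eta,\eta'$ be steps whose stacks, taken together, have a common point, which we choose in $G$. Each stack represents all $c$ colours at that point, so the two stacks eventually have the same descendants. Hence
\begin{equation}\label{eq:merge}
\sigma^j(\eta-\eta')\in E\quad\text{for all large }j.
\end{equation}

Now let $\eta=\eps_P+[\gamma]$, where $\gamma$ is a sum of paths from $(o,0)$ to the initial vertices of the $e_i$. Then $\tr\eta=cH$. Being dense, $\Lambda$ is generated by finitely many elements $u$ so small that~\eqref{eq:merge} applies to $\eta$ and $X^u\eta$. By density again, \eqref{eq:merge} applies to $\sigma\eta$ and $X^v\eta$ for some $v\in\Lambda$. For $j$ large, $\eps=\sigma^j\eta$ therefore has the three stated properties.

Finally, the elements $1-X^u$ with $u\in\lambda^j\Lambda$ generate an ideal of height $d\geq2$. So $\eps\in B$, with $\eps^+=\eps$ and $\eps^-=\eps-\one$.
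\end{proof}

The coincidence rank can now be read from the module $B$.

\begin{prop}\label{prop:ideal}
We have $\delta(B)=I+cR$.
\end{prop}
\begin{proof}
One inclusion follows from $\delta(E)=I$ and $\delta(\eps)=c$. For the other, let $y\in B$. Corollary~\ref{cor:tail}, applied to $E\otimes\Qq$, gives $\tau(y)=m\one$ with $m\in\Qq$. Thus $y^+=m\one$ for $t\gg0$, and taking traces gives $\delta(y)(1)=cm$. It remains to show that $m$ is an integer.

On a bounded interval, $y^+$ is a finite rational combination of translates of an element of $E$. So there is a least positive integer $D$ such that $Dy^+$ has integer values. Suppose that a prime $p$ divides $D$. As $pR$ has height one, there is $h\in R\setminus pR$ with $hy\in E$. The reduction of $Dy^+$ modulo $p$ is then nonzero, vanishes for $t\ll0$, and is annihilated by $h$. This contradicts Lemma~\ref{lem:div}. Hence $D=1$.
\end{proof}

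\section{Main results}

\subsection{Eigenvalues forced by a failure of coincidence}
Let $p$ be a prime dividing $c$, and put $\mm=I+pR$. Let $S\cong\Zz_p[[T_1,\dots,T_d]]$ be the $\mm$-adic completion of $R$. It is a regular local ring of dimension $d+1$. We refer to~\cite{BH} for the standard facts on reflexive modules and grade used in the next proof.

\begin{lemma}\label{lem:alg}
Let $E'\subseteq B'$ be finitely generated $S$-modules, with $B'$ reflexive and $B'/E'$ torsion. Let $\delta:B'\to S$ be linear, with $\delta(E')=IS$ and $\delta(B')=IS+cS$. Suppose that some $\eps'\in B'$ satisfies $\delta(\eps')=c$, and $(1-X^u)\eps'\in E'$ for all $u$ in a subgroup of finite index of $\Lambda$. Then $E'$ cannot be generated by fewer than $d+2$ elements.
\end{lemma}
\begin{proof}
The ideal $\mathfrak b=IS+cS$ is proper and has height $d+1\geq3$. The kernel $K$ of $\delta$ on $B'$ is reflexive. Suppose that it has rank at most one. Then it is free, since $S$ is factorial. As
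\[
\Ext^1_S(\mathfrak b,S)=\Ext^2_S(S/\mathfrak b,S)=0,
\]
we get $B'\cong K\oplus\mathfrak b$, so that $\mathfrak b$ is reflexive. This is false, because $\mathfrak b^{**}=S$. Hence $K$ has rank at least $2$.

Now localize at the prime $\mathfrak p=IS$. The ring $S_{\mathfrak p}$ is regular of dimension $d$ and contains $\Qq$. So $c$ is a unit in it, and the elements $1-X^u$ of the hypothesis generate its maximal ideal. Thus $\mathfrak pS_{\mathfrak p}\,\eps'\subseteq E'_{\mathfrak p}$. The map $y\mapsto\delta(y)\eps'/c$ is then a projection of $E'_{\mathfrak p}$, and
\[
E'_{\mathfrak p}\cong\mathfrak pS_{\mathfrak p}\oplus(E'\cap K)_{\mathfrak p}.
\]
The first summand needs $d$ generators. The second has rank at least $2$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\sigma$ be a primitive substitution whose Perron eigenvalue is a Pisot number of degree $d\geq2$, and let $\chi=fg$ be as in~\eqref{eq:chi}. Suppose that $c>1$, which is the case if the tiling flow does not have pure discrete spectrum. Let $p$ be a prime factor of $c$.
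\begin{enumerate}
\item The degree of $g$ is at least $2$.
\item If $p\nmid f(0)$, then $g$ has at least two nonzero roots in $\overline{\mathbb F}_p$, counted with multiplicity.
\item If $p\nmid f(0)$ and $d=2$, then $f$ divides $g$ in $\Fp[x]$.
\end{enumerate}
\end{thm}
\begin{proof}
For a finitely generated $R$-module $N$, write $\widehat N=N\otimes_RS$. As $S$ is flat over $R$, we have $\widehat E\subseteq\widehat B$, and $\widehat B$ is reflexive.

\medskip
(1) By Propositions~\ref{prop:eps} and~\ref{prop:ideal}, Lemma~\ref{lem:alg} applies to $\widehat E$, $\widehat B$ and $\eps$. Since $E$ is a quotient of $C$, it is generated by $\deg\chi$ elements. So $\deg\chi\geq d+2$.

\medskip
(2) We apply the same lemma to the part of these modules on which $\sigma$ is invertible. As $p\nmid f(0)$, multiplication by $\lambda$ is invertible on $\Lambda/p\Lambda$. Hence $h\mapsto h^\sigma$ induces an automorphism of each finite ring $R/\mm^i$.

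Let $N$ be one of $C,E,B,R$. The map $\sigma$ acts on the finite set $N/\mm^iN$. For large $n$, its power $\sigma^{n!}$ is therefore an idempotent that does not depend on $n$. This idempotent is linear, because it is the identity when $N=R$. In the limit we obtain an $S$-linear idempotent $\pi$ of $\widehat N$. It commutes with the maps $C\to E\to B$, and it satisfies $\delta\pi=\delta$.

The module $\pi\widehat B$ is a direct summand of $\widehat B$, so it is reflexive. Thus $\pi\widehat E$, $\pi\widehat B$ and $\pi\eps$ satisfy the hypotheses of Lemma~\ref{lem:alg}. By~\eqref{eq:C}, the space $\pi\widehat C/\mm\pi\widehat C$ is the eventual image of $M$ on $\Ret/p\Ret$. Its dimension is the number of nonzero roots of $\chi$ modulo $p$. By Nakayama's lemma, $\pi\widehat C$ and its quotient $\pi\widehat E$ are generated by that many elements. So there are at least $d+2$ such roots, and $f$ accounts for $d$ of them.

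\medskip
(3) The map $\sigma$ acts linearly on $Q=E/\mm E$, which is a quotient of $\Ret/p\Ret$. We shall find two copies of $\Lambda/p\Lambda$ in $Q$, one as a quotient and one as a subspace.

First, $\delta$ induces a surjection
\[
L:Q\to I/\mm I\cong\Lambda/p\Lambda,
\]
where $1-X^u$ corresponds to $u$. We have $L\sigma=\lambda L$.

Next, let $\Lambda'=\lambda^j\Lambda$ be as in Proposition~\ref{prop:eps}. Its index in $\Lambda$ is prime to $p$. For $u\in\Lambda'$, let $J(u)\in Q$ be the class of $(1-X^u)\eps$. The identities
\begin{align*}
(1-X^{u+v})\eps&=(1-X^u)\eps+X^u(1-X^v)\eps,\\
\sigma\big((1-X^u)\eps\big)&=(1-X^{\lambda u})\eps+(1-X^{\lambda u})(\sigma\eps-\eps)
\end{align*}
show that $J$ is additive and that $\sigma J(u)=J(\lambda u)$. Moreover $LJ(u)=cu=0$.

We claim that $J$ is injective on $\Lambda'/p\Lambda'$. Suppose that $J(u)=0$ with $u\notin p\Lambda'$. Let $X_1,X_2$ be the monomials of a basis of $\Lambda$, and write
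\[
1-X^u=(1-X_1)r_1+(1-X_2)r_2,\qquad r_1,r_2\in R.
\]
The integers $r_1(1),r_2(1)$ are the coordinates of $u$, so they are not both divisible by $p$.

Reduce all colour functions modulo $p$, and let $\bar E$ and $\bar\eps$ be the images of $E$ and $\eps$ in $F_{\Fp}$. As in Proposition~\ref{prop:eps}, we have $\bar\eps\in\bar E^{**}$ and $\tau(\bar\eps)=\one$, the hull being taken over $\Fp[\Lambda]$. Since $J(u)=0$, there are $\psi_1,\psi_2\in\bar E$ such that the elements $y_i=r_i\bar\eps-\psi_i$ of $\bar E^{**}$ satisfy
\[
(1-X_1)y_1+(1-X_2)y_2=0.
\]
No prime of height one contains both $1-X_1$ and $1-X_2$. Hence
\[
y=\frac{y_1}{1-X_2}=-\frac{y_2}{1-X_1}
\]
belongs to $\bar E^{**}$. By Corollary~\ref{cor:tail} its tail is constant, and so $\tau(y_1)=\tau(y_2)=0$. But $\tau(y_i)=r_i(1)\one$. This contradiction proves the claim.

The characteristic polynomial of $\lambda$ on $\Lambda/p\Lambda$, and on $\Lambda'/p\Lambda'$, is $f$ modulo $p$. The image of $J$ lies in the kernel of $L$, so $f^2$ divides the characteristic polynomial of $\sigma$ on $Q$. It therefore divides $\chi=fg$ in $\Fp[x]$.
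\end{proof}

\begin{cor}\label{cor:letters}
If $|A|\leq d+1$, the tiling flow has pure discrete spectrum. In particular, this holds for every primitive substitution on three letters whose Perron eigenvalue is an irrational Pisot number.
\end{cor}
\begin{proof}
We have $\deg g\leq|A|-d\leq1$, so $c=1$.
\end{proof}

\begin{cor}\label{cor:quad}
Let $\lambda$ be a quadratic unit, and write the characteristic polynomial of $M$ as $fg_1$. If the remainder of the division of $g_1$ by $f$ has coprime coefficients, then the tiling flow has pure discrete spectrum.
\end{cor}
\begin{proof}
The polynomial $g$ divides $g_1$. By Theorem~\ref{thm:main}(3), every prime factor of $c$ divides both coefficients of the remainder.
\end{proof}

The Thue--Morse substitution shows that the hypothesis $d\geq2$ is needed in Corollary~\ref{cor:letters}. The next example, a twisted substitution of the kind used by Baake and G\"ahler~\cite{BG}, shows that the corollary fails on $2d$ letters.

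\begin{example}\label{ex:twist}
Take the letters $1,\dots,d,\bar1,\dots,\bar d$. Let $\sigma$ commute with the bar involution, and put
\[
\sigma(i)=1\,1\,\overline{i+1}\quad(i<d),\qquad\sigma(d)=1.
\]
This substitution is primitive. Its Perron eigenvalue satisfies $\lambda^d=2\lambda^{d-1}+\dots+2\lambda+1$, so it is a Pisot unit of degree $d$ by~\cite{Bra}.

The word $\sigma^2(1)$ begins with $11\bar2\,11\bar2\,\bar1$. Its fourth and seventh letters are $1$ and $\bar1$, and their distance is the length of the return word $11\bar2$. Tiles $1$ and $\bar1$ on the same interval are separated, since $\sigma^j(1)$ and $\sigma^j(\bar1)$ differ at every position. By Theorem~\ref{thm:overlap}, the spectrum is not pure discrete.

For $d=2$ we have $f=x^2-2x-1$ and $g=(x-1)^2$, which agree modulo $2$. So both the number of letters in Corollary~\ref{cor:letters} and the conclusions of Theorem~\ref{thm:main} are optimal in degree two.
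\end{example}

\subsection{Balanced words, cohomology and Abelian comparability}
Let $T$ be the shift on $X_\sigma$. We need a familiar property of coboundaries; compare~\cite{Ada,BCE}. It holds for every primitive substitution.

\begin{lemma}\label{lem:cob}
Let $\omega:\Zz^A\to\Rr$ be linear, and suppose that $\omega(x_0)=h(Tx)-h(x)$ for a continuous function $h$ on $X_\sigma$. Then $\omega(M^jr)\to0$ for every $r\in\Ret$. If $h$ is locally constant, then $\omega(M^jr)=0$ for large $j$.
\end{lemma}
\begin{proof}
Let $w$ be a return word with first letter $a$. The factor $\sigma^j(wa)$ begins and ends with $\sigma^j(a)$. Take a point of $X_\sigma$ containing this factor, and let $x,x'$ be its shifts to the middles of these two copies. The word read between them has the Parikh vector of $\sigma^j(w)$. Hence $\omega(\sigma^j(w))=h(x')-h(x)$, and $x,x'$ agree on a central window whose size tends to infinity with $j$.
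\end{proof}

An infinite word has \emph{bounded Abelian complexity} if the number of Parikh vectors of its factors of length $n$ is bounded in $n$. Equivalently, it is $C$-balanced for some $C$. Sturmian words are the basic example. In the next statement $\lambda$ is not assumed to be Pisot, and $M$ is not assumed to be irreducible or invertible.

\begin{thm}\label{thm:bal}
Let $\Ww$ be a fixed point of a primitive substitution whose Perron eigenvalue $\lambda>1$ is an algebraic unit. If $\Ww$ has bounded Abelian complexity, then the subshift generated by $\Ww$ has pure discrete spectrum.
\end{thm}
\begin{proof}
Let $\rho$ be the vector of letter frequencies, which is a Perron eigenvector of $M$. By balance and the Gottschalk--Hedlund theorem, $x\mapsto\omega(x_0)$ is a continuous coboundary for every linear form $\omega$ with $\omega(\rho)=0$. By Lemma~\ref{lem:cob}, $M^jr$ tends to $0$ modulo $\Rr\rho$ for every $r\in\Ret$. So all roots of $\chi$ except the simple root $\lambda$ have modulus less than $1$.

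Thus $\lambda$ is a Pisot number, of degree $d\geq2$ because it is a unit. The polynomial $g$ is monic, has integer coefficients, and has all its roots in the open unit disc. So $g$ is a power of $x$. Theorem~\ref{thm:main}(2) gives $c=1$, and the tiling flow has pure discrete spectrum.

Finally, $\ell(x_0)-\ell(\rho)$ is a continuous coboundary. Hence the tiling flow is conjugate to a suspension of $(X_\sigma,T)$ with constant roof, and $(X_\sigma,T)$ has pure discrete spectrum too.
\end{proof}

The Thue--Morse word is balanced, has $\lambda=2$, and does not have pure discrete spectrum. So the hypothesis that $\lambda$ is a unit cannot be dropped.

We next return to the problem raised after Theorem~\ref{thm:barge}.

\begin{cor}\label{cor:coh}
If some prime factor of $c$ does not divide the norm of $\lambda$, then $\dim H^1(\Omega;\Qq)\geq d+2$. In particular, for $d\leq3$ we have $\dim H^1(\Omega;\Qq)\geq2d-1$, whatever the value of $c$.
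\end{cor}
\begin{proof}
The space $H^1(\Omega;\Qq)$ is the space of locally constant rational functions on $X_\sigma$ modulo coboundaries. By Lemma~\ref{lem:cob}, a rational linear form $\omega$ whose class is zero vanishes on the eventual image of $M$ on $\Ret\otimes\Qq$. So $\dim H^1(\Omega;\Qq)$ is at least the number of nonzero roots of $\chi$. This number is at least $d+2$ by Theorem~\ref{thm:main}(2).
\end{proof}

The last consequence concerns the comparison of words with which we began.

\begin{cor}\label{cor:sc}
Suppose that the characteristic polynomial of $M$ is $x^mf(x)$, and that either $m\leq1$ or $\lambda$ is a unit. Then~\eqref{eq:sc} holds for all letters $a,b$. In particular, any two fixed points of $\sigma$ are Abelian comparable, and they agree on arbitrarily long segments.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main} we have $c=1$. Since $f$ divides $\chi$, the matrix $M$ is nilpotent on $\Zz^A/\Ret$. By Lemma~\ref{lem:graph}, the boundary map identifies this group with the group of $0$-chains of degree zero on $\Gamma$. Hence some power $\sigma^i$ sends every vertex of $\Gamma$ to $o$.

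The words $\sigma^i(a)$ and $\sigma^i(b)$ can therefore both be read as paths from $(o,0)$. Their first tiles meet, so they are not separated. This gives factorizations as in~\eqref{eq:sc} with $\ell(v)=\ell(v')$. On the kernel of $\ell$ in $\Qq^A$, the matrix $M$ has characteristic polynomial $x^m$. So $\sigma^m(v)$ and $\sigma^m(v')$ are Abelian equivalent, and applying $\sigma^m$ gives~\eqref{eq:sc}. The last assertion follows by applying further powers of $\sigma$.
\end{proof}

\section{Future work}
Let $n(d)$ be the least number of letters of a primitive substitution whose Perron eigenvalue is a Pisot number of degree $d\geq2$ and whose tiling flow does not have pure discrete spectrum. We have shown that $d+2\leq n(d)\leq2d$, so that $n(2)=4$. We have not closed the gap for $d\geq3$, and the first open case is that of five letters in degree three.

The proof of Theorem~\ref{thm:main}(3) uses the hypothesis $d=2$ only to show that $J$ is injective. If $J$ were injective in every degree, then $2d$ would be the exact threshold for units, and Theorem~\ref{thm:barge} would extend to all coincidence ranks and all degrees.

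\end{document}
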